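\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\def\EMPH#1{\textbf{\emph{\boldmath #1}}}
\def\etal{\emph{et~al.}}

\begin{document}

\title{Exact Planarization and Near-Optimal Distance Emulators\\ for Minor-Free Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The best compact representations of exact distances in planar graphs rest on one fact: two paths that cross must meet. This fact fails in graphs that merely exclude a fixed minor. A basic question is whether the distances in such graphs are really harder to represent.

We prove that they are not, up to polylogarithmic factors. For every $n$-vertex undirected graph $G$ excluding a fixed minor, we construct in polynomial time a \emph{planar} graph $H$ of size $\tilde O(n)$ with $\tilde O(1)$ copies of each vertex of $G$. The distance between any two vertices of $G$ is \emph{exactly} the distance in $H$ between their closest copies. If $G$ is unweighted then so is $H$.

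In particular, any $k$ terminals in an unweighted minor-free graph have a distance emulator of size $\tilde O(\min(k^2,\sqrt{k\cdot n}))$, which matches the planar lower bound. Every exact distance labeling or oracle for planar graphs extends to minor-free graphs with polylogarithmic loss. Finally, a class of graphs excludes a minor if and only if each of its $k$-point metrics is the pointwise minimum of $\log^{O(1)}k$ planar metrics.
\end{abstract}

\section{Introduction}

Let $G$ be an $n$-vertex graph with a set $T$ of $k$ \EMPH{terminals}. A \EMPH{distance emulator} is a graph containing $T$, possibly weighted and directed, in which all distances between terminals are the same as in $G$. When $G$ is sparse, the clique on $T$ and $G$ itself give emulators of size $O(\min(k^2,n))$. For unweighted planar graphs one can do much better. Abboud, Gawrychowski, Mozes, and Weimann~\cite{agmw} encoded the terminal distances in $\tilde O(\min(k^2,\sqrt{k\cdot n}))$ bits,\footnote{The notation $\tilde O(\cdot)$ hides a constant depending on the excluded minor, and a power of $\log n$ whose exponent is an absolute constant.} matching a lower bound that follows from Gavoille, Peleg, P\'erennes, and Raz~\cite{gppr}. Chang, Gawrychowski, Mozes, and Weimann~\cite{cgmw} then achieved the same bound with an emulator.

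These results belong to a large theory of exact distances in planar graphs, which also includes almost optimal distance oracles~\cite{oracles} and recent tight bounds for the distances to a single face~\cite{fmw,rw}. The theory is built on the Monge property, that is, on the fact that crossing paths intersect.

The natural next step beyond planar graphs is the family of graphs excluding a fixed minor. For \emph{approximate} distances this step has been taken successfully: path separators~\cite{thorup,ag} and small tree covers~\cite{cclmst} exist in all minor-free graphs. For \emph{exact} distances, the main tool beyond vertex separators has been VC dimension~\cite{lw,kz}, and the resulting exponents deteriorate as the excluded minor grows. To our knowledge, no polynomial improvement over $O(\min(k^2,n))$ was known for emulators of minor-free graphs.

One could hope to reduce the minor-free case to the planar case by an embedding. Graphs of bounded genus embed into random planar graphs with constant expected distortion~\cite{is}. However, already for graphs of bounded treewidth such an embedding needs distortion $\Omega(\log n)$~\cite{cg}. Two relaxations have been useful for other targets. In a \emph{one-to-many} or \emph{clan} embedding~\cite{bm,fl} each vertex has several copies. In a \emph{cover}~\cite{gkr} there are several target graphs, and each pair of vertices needs to be served by only one of them. With trees as targets, exactness is expensive: planar graphs may need $\Omega(\sqrt n)$ trees~\cite{gkr}.

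What if the targets are planar graphs? We show that polylogarithmically many copies then suffice, with no distortion at all.

\paragraph*{Our results.}
Except for emulators, all graphs in this paper are undirected and have non-negative edge weights. We write $w(G)$ for the total weight of $G$, and $|G|$ for its number of vertices and edges.

\begin{theorem}
\label{Th:main}
Fix $t$, and let $G$ be an $n$-vertex $K_t$-minor-free graph. One can construct in polynomial time a planar graph $H$ and pairwise disjoint nonempty sets $f(v)\subseteq V(H)$ of size $\tilde O(1)$, one for each vertex $v$ of $G$, such that
\begin{equation}
\label{E:unfold}
d_G(u,v) ~=~ \min_{u'\in f(u),\; v'\in f(v)} d_H(u',v') \qquad\text{for all } u,v\in V(G).
\end{equation}
Moreover, $|H|=\tilde O(n)$ and $w(H)=\tilde O(w(G))$. If $G$ is unweighted, then $H$ can be taken to be unweighted.
\end{theorem}

The theorem lets us use planar results as black boxes. Its last sentence is needed for emulators, since weighted planar graphs admit no nontrivial compression~\cite{gppr,agmw}.

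\begin{corollary}
\label{C:emulator}
Any $k$ terminals in an $n$-vertex unweighted $K_t$-minor-free graph have a distance emulator of size $\tilde O(\min(k^2,\sqrt{k\cdot n}))$. The emulator is a directed graph with integer weights in $[0,n]$, and can be constructed in polynomial time.
\end{corollary}

This determines, up to polylogarithmic factors, the size of such emulators for every minor-closed class of unweighted graphs. If the class omits a planar graph, then it has bounded treewidth~\cite{rs5} and size $O(k)$ suffices~\cite{knz}. If it contains all graphs, then the terminal distances carry $\Omega(k^2)$ bits. In every other case the answer is $\tilde\Theta(\min(k^2,\sqrt{k\cdot n}))$.

\begin{corollary}
\label{C:labels}
Suppose that planar graphs with at most $n$ vertices have exact distance labels of $\ell(n)$ bits. Then $n$-vertex $K_t$-minor-free graphs have exact distance labels of $\tilde O(\ell(n'))$ bits, for some $n'=\tilde O(n)$. The same holds for the space and the query time of exact distance oracles. Both statements hold for unweighted graphs, and for graphs with polynomially bounded integer weights.
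\end{corollary}

Thus the optimal exponent of the label length for unweighted graphs, a question raised for planar graphs in~\cite{gppr}, is the same in all proper minor-closed classes that contain the planar graphs.

Excluding a minor is exactly the right hypothesis. Call a metric a \emph{$\mathcal C$-metric} if it is induced on a set of vertices by some weighting of a graph in the class $\mathcal C$.

\begin{corollary}
\label{C:char}
If a class $\mathcal C$ excludes some minor, then every $k$-point $\mathcal C$-metric is the pointwise minimum of $O(\log^{O(1)}k)$ planar metrics. Otherwise, some $k$-point $\mathcal C$-metrics require $\Omega(k)$ planar metrics.
\end{corollary}

Our construction takes polynomial time, whereas the planar emulator of~\cite{cgmw} is built in near-linear time. We have not optimized the exponent of the logarithm, and we do not know whether a constant number of copies suffices. The proof does not apply to directed input graphs.

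\paragraph*{Techniques.}
We call a graph $H$ with disjoint nonempty sets $f(v)$ satisfying~\eqref{E:unfold} an \EMPH{unfolding} of $G$, and the elements of $f(v)$ the \EMPH{copies} of $v$. The unfolding has \EMPH{load} $\lambda$ if $|f(v)|\le\lambda$ for all $v$, $|H|\le\lambda|G|$, and $w(H)\le\lambda\, w(G)$. An unfolding of an unfolding is an unfolding, and the loads multiply.

By the structure theorem of Robertson and Seymour~\cite{rs16}, minor-free graphs arise from planar graphs through handles and crosscaps, vortices, apices, and clique-sums. All of these except vortices can be unfolded with standard tools. To describe vortices, say that $G$ is \EMPH{$c$-embedded} if it is an edge-disjoint union $G_0\cup G_1\cup\dots\cup G_s$, with $s\le c$, as follows.
\begin{itemize}
\item The graph $G_0$ is drawn on a compact connected surface of Euler genus at most $c$ with $s$ boundary circles. It meets the circles only in vertices, called \EMPH{boundary vertices}.
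\item The \EMPH{vortices} $G_1,\dots,G_s$ are vertex-disjoint. The $j$th vortex shares with $G_0$ exactly the vertices on the $j$th circle, say $b_1,\dots,b_N$ in order. It has a path decomposition with \EMPH{bags} $X_1,\dots,X_N$, where $b_i\in X_i$ and $|X_i|\le c$.
\end{itemize}
Thus both ends of each vortex edge lie in a common bag, and the bags containing any given vertex are consecutive. All vertices of the vortices, including the boundary vertices, are \EMPH{vortex vertices}. When the surface is a disk we call $G$ a \EMPH{$c$-vortex graph}. Our main technical contribution is the following lemma, proved in Section~\ref{S:vortex}.

\begin{lemma}
\label{L:vortex}
For fixed $c$, every $c$-vortex graph of size $n$ has a planar unfolding of load $\tilde O(1)$. If the graph has integer weights then so does the unfolding.
\end{lemma}

The difficulty is that a shortest path may enter and leave the vortex many times, and inside the vortex it may cross other shortest paths without meeting them. The idea is that a large family of shortest paths cannot bounce off the vortex twice and remain spread out. Two paths that bounce in the same manner must meet, unless one slips under the other through a small bag. Two shortest paths that meet at both bounces coincide in between. Consequently a few \emph{hubs} hit the whole family. It follows that, apart from a prefix and a suffix that can be stored in pendant trees, a shortest path needs only two shortcuts through hubs. These shortcuts can be drawn in the plane in place of the vortex.

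Several ingredients are borrowed. Separating a graph by shortest paths and vortex bags goes back to Thorup~\cite{thorup} and Abraham and Gavoille~\cite{ag}. We keep the shortcuts light with the Steiner shortest-path trees of Elkin and Solomon~\cite{es}. In Section~\ref{S:construction} we remove the genus with a bounded part of the universal cover, in the spirit of Kutz~\cite{kutz}, and we treat apices and clique-sums with shortest-path trees, as in~\cite{gkr}.

\section{Planar Unfoldings of a Single Vortex}
\label{S:vortex}

Throughout, $c$ is a constant. We break ties between paths by adding $\varepsilon 2^i$ to the weight of the $i$th edge, for an infinitesimal $\varepsilon>0$. This gives a unique \EMPH{canonical} shortest path between any two connected vertices. If two canonical paths share two vertices, then they share the subpath between them. The canonical paths to a vertex $h$ form a tree $T_h$ rooted at $h$. The perturbation is used for nothing else.

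\subsection{Cells and passages}
\label{SS:cells}

\paragraph{Chords and gates.}
We describe this step for any $c$-embedded graph in which every component contains a vortex vertex, because it is used again in Section~\ref{S:construction}.

The \EMPH{ray} of a vertex of $G_0$ is the canonical path to its nearest vortex vertex, which we call the \EMPH{foot} of the ray. The foot is the only vortex vertex on the ray. Hence the ray lies in $G_0$ and its foot is a boundary vertex. The rays form a spanning forest of $G_0$, with one tree for each boundary vertex. Let $G_0^\circ$ be the drawing obtained by contracting each tree to its boundary vertex.

Suppose we are given a family of \emph{arcs}: curves between boundary vertices whose interiors avoid $G_0^\circ$, the boundary of the surface, and each other. Undo the contraction, so that each end of an arc is attached to some vertex of $G_0$. Prolong this end along the ray of that vertex, and push it slightly to the left, so that it avoids all vertices and reaches the boundary next to the foot. (Left refers to a fixed orientation of a neighborhood of the tree.) Two rays that meet continue together to their foot, so the pushed curves can be drawn side by side.

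The arcs thereby become pairwise disjoint simple curves, which we call \EMPH{chords}. We split each chord in the middle into two \EMPH{gates}, each running along one ray. A point where a gate crosses an edge is a \EMPH{gate point}. A gate with ray $Q$ crosses only edges outside $Q$. It crosses them next to an endpoint that lies on $Q$, and at most once for each such endpoint.

\begin{lemma}
\label{L:gate}
A canonical path crosses each gate at most twice. If it crosses a gate twice, then all its vertices between the two crossings lie on the ray of the gate.
\end{lemma}

\begin{proof}
The path and the ray are both canonical, so their intersection is empty or a common subpath. The gate can cross only the edge just before this subpath and the edge just after it, once each.
\end{proof}

\paragraph{Preprocessing.}
Now let $G=G_0\cup G_1$ be a $c$-vortex graph of size $n$, with boundary vertices $b_1,\dots,b_N$. Components without vortex vertices are planar, and we set them aside. By adding isolated boundary vertices we assume $N\ge4$.

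To each vortex vertex $z$ we attach a new vortex vertex of degree one by an edge of weight zero, and we put the new vertex in one bag containing $z$. This at most doubles the size of the bags. The new vertices and the non-vortex vertices are called \EMPH{ordinary}. It suffices to establish~\eqref{E:unfold} for ordinary vertices, since each new vertex can stand in for its neighbor.

\paragraph{Cells.}
All vertices of $G_0^\circ$ lie on the boundary of the disk. So the polygon $b_1\cdots b_N$ has a triangulation whose diagonals can be drawn as arcs: draw an arc beside an edge for each diagonal already present, and add further diagonals inside faces.

Turn these arcs into chords. The chords cut the disk into $N-2$ regions, one for each triangle, and each region contains at most three boundary vertices. Adjacent regions form a tree of maximum degree three. Recursively splitting this tree at a balanced edge gives a binary hierarchy of \EMPH{cells} with $O(\log n)$ levels. The root cell is the disk, each non-leaf cell is split into its two children by a chord, and the leaves are the $N-2$ regions. Each cell is a disk with $O(\log n)$ gates on its boundary.

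Remove from the boundary circle one point between $b_N$ and $b_1$. A cell $R$ meets the rest of the circle in $O(\log n)$ intervals, its \EMPH{rims}. The \EMPH{corners} of $R$ are the following $O(\log n)$ vortex vertices:
\begin{itemize}
\item the vertices of $X_i$, whenever $b_i$ is the first or last boundary vertex on a rim of $R$;
\item the feet of the rays of the gates on the boundary of $R$;
\item if $R$ is a leaf, the vertices of $X_i$ for every $b_i\in R$.
\end{itemize}

Cut each edge of $G_0$ into \EMPH{pieces} at its gate points. Each vortex edge is a single piece; we choose a bag $X_i$ containing both its ends, and regard the piece as lying in the cells that contain $b_i$. Every piece now lies in exactly one leaf. Let \EMPH{$G_R$} be the graph formed by the edges all of whose pieces lie in $R$. Cells that are not nested have edge-disjoint graphs $G_R$. An ordinary vertex belongs to $G_R$ for at most one cell of each level.

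We will use the following observation.
\begin{quote}
$(\ast)$ Let $z$ be a vortex vertex incident to a piece in $R$, and suppose $z$ is not a corner of $R$. Then the vertices $b_i$ with $z\in X_i$ are consecutive on a single rim of $R$.
\end{quote}
Indeed, one of these $b_i$ lies in $R$, their indices are consecutive, and none of them is first or last on a rim. In particular all pieces at $z$ lie in $R$. So a path can enter or leave $R$ only at a corner of $R$, or at a gate point on the boundary of $R$.

\paragraph{Passages.}
Let $P$ be an oriented canonical path. A \EMPH{visit} of $P$ to a cell $R$ is a maximal subpath consisting of pieces in $R$. A visit includes its two ends, which need not be vertices. It is a \EMPH{passage} through $R$ if it contains a vortex vertex, and either $R$ is a leaf or the visit contains neither the first nor the last piece of $P$.

We give each passage $V$ through $R$ a \EMPH{type} and a set $X(V)$ of $O(1)$ vortex vertices.
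\begin{itemize}
\item If $V$ contains a corner of $R$, its type is $(R,z)$, where $z$ is the first such corner. We set $X(V)=\emptyset$. Every passage through a leaf is of this kind.
\item Otherwise $V$ starts on a gate $A_1$ and ends on a gate $A_2$ of $R$. These gates are different, since otherwise $V$ would contain the foot of the ray by Lemma~\ref{L:gate}. The first vortex vertex of $V$ is a boundary vertex $b_e$ on some rim $I$ of $R$. The type of $V$ is $(R,A_1,A_2,I)$, and $X(V)=X_e$.
\end{itemize}
There are $O(\log^3n)$ types for each cell. The next lemma is our substitute for the Monge property.

\begin{lemma}
\label{L:cross}
Let $V$ and $V'$ be passages of the same type. Then they share a vertex, or $V'$ meets $X(V)$, or $V$ meets $X(V')$.
\end{lemma}

\begin{proof}
This is clear for a type $(R,z)$. Let the type be $(R,A_1,A_2,I)$, and suppose $V$ and $V'$ share no vertex. Then they share no piece either, because both would follow the edge of that piece to a vertex inside $R$.

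Let $\alpha$ and $\alpha'$ be the initial parts of $V$ and $V'$ up to their first vortex vertices. They are disjoint curves from $A_1$ to $I$ through the interior of the disk $R$. They cut $R$ into three parts, and the middle part meets the boundary of $R$ only in $A_1$ and $I$. So $A_2$ lies in an outer part. By symmetry, assume that $\alpha$ separates $\alpha'$ from $A_2$ in $R$. Let $b_e$ be the end of $\alpha$.

Suppose $V'$ avoids $X(V)=X_e$, and let $z$ be a vortex vertex of $V'$. By $(\ast)$, the vertices $b_i$ with $z\in X_i$ are consecutive on one rim, and $b_e$ is not among them. So they lie on one side of $\alpha$, which we call the side of $z$. If $z$ is a boundary vertex, this is the side on which it is drawn. The two ends of a vortex edge of $V'$ share a bag, so they have the same side. The other pieces of $V'$ are drawn in $R$ and avoid $\alpha$. Thus $V'$ never changes sides and cannot reach $A_2$, a contradiction.
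\end{proof}

\subsection{Hubs}

\begin{lemma}
\label{L:hit}
For any two types $\theta_1,\theta_2$ there is a set $Z(\theta_1,\theta_2)$ of $O(\log^2n)$ vertices with the following property. Let $P$ be a canonical path with passages $V_1,V_2$ of types $\theta_1,\theta_2$, where $V_1$ ends no later than $V_2$ starts. Then $P$ contains a vertex of $Z(\theta_1,\theta_2)$ between the end of $V_1$ and the last vortex vertex of $V_2$, inclusive.
\end{lemma}

\begin{proof}
We use the classical argument that tournaments have small dominating sets. Suppose each member $\tau$ of a family of size $n^{O(1)}$ has a \emph{target} subpath and a set $Y_\tau$ of $O(1)$ vertices. Suppose also that for any two members $\tau,\tau'$, possibly equal, $Y_\tau$ meets the target of $\tau'$ or $Y_{\tau'}$ meets the target of $\tau$. By averaging, some $Y_\tau$ meets at least half of the targets. Discarding those members and repeating, we find $O(\log n)$ vertices that meet all targets.

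Our family consists of the $n^{O(1)}$ triples $\tau=(P,V_1,V_2)$ as in the statement. Let $S_\tau$ be the part of $P$ from the end of $V_1$ to the last vortex vertex of $V_2$. Let $m_\tau$ be the first vertex of $G$ on $S_\tau$.

We claim that $m_\tau=m_{\tau'}$ whenever $V_1,V_1'$ share a vertex $z_1$ and $V_2,V_2'$ share a vertex $z_2$. Both paths traverse the canonical path from $z_1$ to $z_2$, and the ends of $V_1$ and $V_1'$ lie on it. These two passages are visits to the same cell. So both end where the longest prefix of that path inside the cell ends. This proves the claim.

First use the target $V_1\cup S_\tau$ and the set $Y_\tau=\{m_\tau\}\cup X(V_1)\cup X(V_2)$. The hypothesis holds by the claim and by Lemma~\ref{L:cross}, applied to $V_1,V_1'$ and to $V_2,V_2'$. We obtain a set $Z_1$ of $O(\log n)$ vertices.

Next, for each $z\in Z_1$, consider the triples with $z\in V_1$. For these use the target $S_\tau$ and the set $Y_\tau=\{m_\tau\}\cup X(V_2)$. All their first passages share $z$, so the hypothesis holds by the claim and by Lemma~\ref{L:cross}, applied to $V_2,V_2'$. We obtain a set $Z_z$ of $O(\log n)$ vertices. The union of $Z_1$ and all the sets $Z_z$ meets every $S_\tau$.
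\end{proof}

A cell is \EMPH{near} $R$ if it is a child of $R$ or a child of an ancestor of $R$. Every cell other than the root is near itself, and a cell near $R$ is also near every descendant of $R$.

The \EMPH{hubs} of $R$ are the corners of all cells near $R$, together with the vertices of $Z(\theta_1,\theta_2)$ for all types $\theta_1,\theta_2$ of passages through cells near $R$. There are $O(\log^4 n)$ such types. So each cell has at most $M=O(\log^{10}n)$ hubs, which we number arbitrarily. A hub of $R$ need not lie in $R$.

\subsection{Sheets}

The unfolding is a disjoint union of planar graphs, called sheets. Each sheet is a copy of $G_0$ with trees attached to it.

\paragraph{Forests and shortcuts.}
Let $h$ be a hub of $R$. Let \EMPH{$F(R,h)$} be the forest formed by the edges of $T_h$ that belong to $G_R$. Each of its trees is rooted at its vertex closest to $h$ in $T_h$. The tree containing $h$, if there is one, is the \EMPH{main tree} of $(R,h)$.

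A \EMPH{port} of $(R,h)$ is a boundary vertex in $R$ that belongs to the main tree, and whose component in $G_0$ has an edge crossing a chord that bounds or splits $R$.

We would like to join $h$ to all its ports by a star, but the star could be too heavy. We use instead the following form of a construction of Elkin and Solomon~\cite{es}. Appendix~\ref{A:details} contains a proof.

\begin{lemma}
\label{L:light}
Let $h,a_1,\dots,a_m$ be vertices in one component of $G$, and let $L=\sum_{i<m} d_G(a_i,a_{i+1})$. There is an ordered weighted tree of size $O(m)$, whose root represents $h$ and whose leaves represent $a_1,\dots,a_m$ from left to right, with the following properties. The distance from the root to $a_i$ is $d_G(h,a_i)$. The distance from $a_i$ to $a_j$ is at least $d_G(a_i,a_j)$. The total weight is at most $d_G(h,a_1)+4L\lceil\log_2m\rceil$. The weights are integers if those of $G$ are.
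\end{lemma}

The \EMPH{shortcut} of $(R,h)$ is this tree for the ports in the order of their indices, with a copy of the main tree glued to it at the root. If there are no ports, the shortcut is just the main tree. If there is no main tree, it is empty.

\paragraph{Selections.}
A \EMPH{selection} is a set of pairs $(R,h)$, with $h$ a hub of $R$, whose cells are distinct and pairwise non-nested. We need a small family of selections such that any one pair, and any two pairs with non-nested cells, occur together in some selection.

For single pairs, choose a level and an index $i\le M$, and select every cell of that level with its $i$th hub (if it has one). For two pairs, name the cells of level $\ell$ by binary strings of length $\ell$. Choose levels $\ell\le\ell'$, indices $i,i'\le M$, a bit position, and a bit value. Select the cells of level $\ell$ that have this value in this position, each with its $i$th hub. Also select the cells of level $\ell'$ that are contained in none of them, each with its $i'$th hub. Altogether there are $O(M^2\log^3n)$ selections.

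\paragraph{The unfolding.}
The \EMPH{sheet} of a selection consists of the following parts.
\begin{enumerate}
\item A copy of $G_0$, called the \EMPH{base}.
\item For each selected pair, a copy of its shortcut. The leaves that represent ports are identified with these ports in the base.
\item For \emph{every} cell $R$ and hub $h$ of $R$, a copy of each tree of $F(R,h)$ whose root is a vertex of $G_0$. Only the root is identified with its vertex in the base.
\end{enumerate}
Let $H$ be the disjoint union of all sheets and of one isolated copy of each ordinary vertex. Every vertex of $H$ has an image in $G$, except for the inner nodes created by Lemma~\ref{L:light}. For an ordinary vertex $v$, let $f(v)$ be the set of vertices with image $v$.

Each sheet is planar. Draw the base on the northern hemisphere of a sphere, and draw the shortcut of each selected pair $(R,h)$ in the mirror image of $R$ in the southern hemisphere. These mirror images have disjoint interiors. All remaining trees are attached at a single vertex.

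No distance is shortened in $H$. An edge outside the trees of Lemma~\ref{L:light} maps to an edge of $G$ of the same weight. A path through such a tree, between two leaves or between a leaf and the root, is at least as long as the distance between their images. So $d_H(u',v')\ge d_G(u,v)$ for all $u'\in f(u)$ and $v'\in f(v)$.

\paragraph{Size analysis.}
Only the weight of the shortcuts needs an argument. For a boundary vertex $b$, let $\delta(b)$ be the distance in $G_0$ from $b$ to the next boundary vertex of its component of $G_0$, or zero if $b$ is the last one. The outer face walk of a component passes through its boundary vertices in order. Hence $\sum_b\delta(b)\le2w(G_0)$.

Consider consecutive ports $a_i,a_{i+1}$ of $(R,h)$. The pairs that lie on the same rim and in the same component of $G_0$ contribute at most $\sum_{b\in R}\delta(b)$ to $L$ in total.

There are only $O(\log n)$ other pairs. First, $R$ has $O(\log n)$ rims. Second, all edges crossing a gate lie in the component of its ray, so the ports lie in $q=O(\log n)$ components. By planarity two components never alternate in the pattern $abab$, so the component changes at most $2q-2$ times along the ports. Each of these other pairs contributes at most $w(G_R)$, since both ports lie in the main tree. Likewise $d_G(h,a_1)\le w(G_R)$. The shortcut therefore has weight
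\[
O\Bigl(\log n\cdot\sum_{b\in R}\delta(b)~+~\log^2n\cdot w(G_R)\Bigr).
\]

The shortcuts of one sheet thus have total weight $O(w(G)\log^2n)$ and total size $O(n)$, and they contain at most one copy of each ordinary vertex. The trees in the third part of a sheet contain $O(M\log n)$ copies of each edge and of each ordinary vertex. Summing over all sheets, the load is $O(M^3\log^4n)=O(\log^{34}n)$.

\subsection{Every distance is realized}

We first record two ways in which a sheet can follow a canonical path $P$. We write $P[x,y]$ for its subpath from $x$ to $y$.

\begin{lemma}
\label{L:bounce}
Let $V$ be a passage of $P$ through $R$ that starts and ends at gate points. Let $b$ and $b'$ be its first and last vortex vertices. Then there are a cell $R^*\subseteq R$ and a hub $h$ of $R^*$ such that every sheet selecting $(R^*,h)$ joins the base copies of $b$ and $b'$ by a walk of length $d_G(b,b')$.
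\end{lemma}

\begin{proof}
Choose a smallest cell $R^*\subseteq R$ with a visit $V^*\subseteq V$ that contains $P[b,b']$ and starts and ends at gate points. We claim that $P[b,b']$ contains a hub $h$ of $R^*$.

If $R^*$ is a leaf, then $b$ is a corner of $R^*$ and hence a hub. Otherwise, split $V^*$ into visits to the children of $R^*$. Suppose only one of them contains a vortex vertex. Each end of that visit is an end of $V^*$, or is shared with a visit that has no vortex vertex. So both its ends are gate points, contradicting the choice of $R^*$. Thus two of the visits are passages, and Lemma~\ref{L:hit} gives the hub.

If $b=b'$ there is nothing more to prove. Otherwise $P[b,b']$ is a canonical path in $G_{R^*}$ through $h$, so it lies in the main tree of $(R^*,h)$. The parts of $V^*$ before $b$ and after $b'$ lie in $G_0$ and reach chords bounding $R^*$. So $b$ and $b'$ are ports, and the shortcut joins them with length $d_G(b,h)+d_G(h,b')=d_G(b,b')$.
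\end{proof}

\begin{lemma}
\label{L:prefix}
Let $P$ start at an ordinary vertex $u$, and let $U$ be a visit to a cell $R$ that is a prefix of $P$. Let $V_1\subseteq U$ and $V_2$ be passages through cells near $R$, where $U$ ends no later than $V_2$ starts. Suppose that $P$ has no vortex vertex from the end of $V_1$ to the start of $V_2$, inclusive. Then $U$ contains a vertex $y$ such that
\begin{itemize}
\item $P$ lies in $G_0$ from $y$ to the start of $V_2$, and
\item every sheet joins a copy of $u$ to the base copy of $y$ by a path of length $d_G(u,y)$.
\end{itemize}
\end{lemma}

\begin{proof}
The passage $V_1$ ends at a gate point. Let $y_0$ be its last vertex. From $y_0$ to the start of $V_2$, every edge of $P$ contains a gate point or has a non-vortex endpoint, and so belongs to $G_0$.

By Lemma~\ref{L:hit}, a hub $h$ of $R$ lies on $P$ after $y_0$. Let $P[u,y]$ be the longest prefix of $P[u,h]$ whose edges belong to $G_R$. Then $y$ lies on $U$, no earlier than $y_0$. This gives the first statement, and shows that $y$ is a vertex of $G_0$. Either $y=u$, or $P[u,y]$ is the path from $u$ to the root of its tree in $F(R,h)$. That tree is attached to the base at $y$ in every sheet.
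\end{proof}

\begin{proof}[Proof of Lemma~\ref{L:vortex}]
Let $P$ be the canonical path between distinct ordinary vertices $u$ and $v$. It remains to find a sheet that joins copies of $u$ and $v$ with length $d_G(u,v)$. If $P$ has no vortex vertex, it lies in the base of every sheet.

Otherwise, let $R_0$ be the smallest cell containing all pieces of $P$. If $P$ contains a hub $h$ of $R_0$, then $P$ lies in the main tree of $(R_0,h)$ and we are done. So assume that \emph{$P$ contains no hub of $R_0$}. Then $R_0$ is not a leaf, and $P$ moves from one child of $R_0$ to the other at some point $x$. Corners of the children are hubs of $R_0$, so $x$ is a gate point. We route the two halves $P[u,x]$ and $P[v,x]$ separately, each to the point $x$ in the base.

\medskip\noindent\emph{Blocks.}
Let $R_0\supset R_1\supset\dots\supset R_q$ be the cells from $R_0$ down to the leaf containing the first piece of $P$. Let $U_\ell$ be the longest prefix of $P[u,x]$ inside $R_\ell$. For $\ell\ge1$ it is a visit of $P$ to $R_\ell$.

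We partition $P[u,x]$ into \emph{blocks}, and give each block a \emph{home}. The first block is $U_q$, with home $R_q$. For each $\ell<q$, the part of $U_\ell$ after $U_{\ell+1}$ splits into visits to the children of $R_\ell$; these are blocks with home $R_\ell$. The homes grow along the half, and the prefix of $P$ up to the end of a block lies in the home of that block. A block that contains a vortex vertex is a passage through a cell near its home.

\medskip\noindent\emph{One half.}
If no block is a passage, then the half lies in the base. Otherwise, let $V$ be the last block that is a passage, and let $R$ be its home. We show that the half can be routed in any sheet selecting one particular pair, whose cell is contained in $R$.

The block $V$ does not end at a vortex vertex, since the next block would then be a passage. So it ends at a gate point. Its last vortex vertex $b$ is a boundary vertex in $R$, and $P[b,x]$ lies in $G_0$.

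Suppose first that $P[u,b]$ contains a hub $h$ of $R$. Then $P[u,b]$ lies in the main tree of $(R,h)$. The vertex $b$ is a port, because $V$ ends on a chord that bounds or splits $R$. The shortcut of $(R,h)$ joins a copy of $u$ to the base copy of $b$ with length $d_G(u,b)$, as required.

Suppose next that $P[u,b]$ contains no hub of $R$. Then $V$ contains no corner of its own cell, so it also starts at a gate point. By Lemma~\ref{L:bounce} we can route all of $V$ by selecting one pair whose cell is contained in $R$. If no earlier block is a passage, then the part of $P$ before $V$ lies in the base.

Otherwise, let $V_1$ be the last earlier block that is a passage, and let $R_\ell\subseteq R$ be its home. If $R_\ell=R$, then Lemma~\ref{L:hit} would give a hub of $R$ on $P[u,b]$. So $R_\ell\ne R$, and $U_\ell$ ends no later than $V$ starts. Both passages go through cells near $R_\ell$, and there is no vortex vertex from the end of $V_1$ to the start of $V$. Lemma~\ref{L:prefix} now routes the part of $P$ before $V$ in every sheet.

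\medskip\noindent\emph{Both halves.}
The same argument applies to $P[v,x]$. If one of the halves has no vortex vertex, then only one pair is needed and we are done. Otherwise, let $V$ and $V'$ be the last passage blocks of the two halves, with homes $R$ and $R'$. If $R$ and $R'$ are not nested, then neither are the cells of the two required pairs, and some sheet selects both.

Finally, suppose $R\subseteq R'$; the other case is symmetric. Then $V$ and the reversal of $V'$ are passages of $P$ through cells near $R$, with no vortex vertex from the end of the first to the start of the second. By Lemma~\ref{L:hit}, $P$ contains a hub of $R$. Hence $R\ne R_0$, and the initial visit of $P$ to $R$ ends no later than $x$. Lemma~\ref{L:prefix} then routes the entire half $P[u,x]$ in every sheet. Only the pair required by the other half needs to be selected.
\end{proof}

\section{Planar Unfoldings of Minor-Free Graphs}
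\label{S:construction}

We now reduce Theorem~\ref{Th:main} to Lemma~\ref{L:vortex}. The \emph{adhesion sets} of a tree decomposition are the intersections of adjacent parts. The \emph{torso} of a part is the subgraph it induces, with each of its adhesion sets turned into a clique. We use the following standard form of the graph minor structure theorem.

\begin{theorem}[Robertson and Seymour~\cite{rs16}; see~\cite{dhk,gkreed} for algorithms]
\label{Th:rs}
For every $t$ there is a $c$ such that every $K_t$-minor-free graph has a tree decomposition in which each adhesion set has at most $c$ vertices, and each torso becomes $c$-embedded after deleting at most $c$ vertices, called its apices. For fixed $t$, the decomposition and the embeddings can be computed in polynomial time.
\end{theorem}

\paragraph{Surfaces.}
Chords also let us remove the genus and merge the vortices into one.

\begin{lemma}
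\label{L:surface}
For fixed $c$, every $c$-embedded graph $G$ has an unfolding of load $O(1)$ that is a disjoint union of $c$-vortex graphs. All its edges are copies of edges of $G$.
\end{lemma}

\begin{proof}
We treat each component without vortex vertices separately: cap off all boundary circles, and open a new hole at one of its vertices $b_1$, with the single bag $\{b_1\}$. We also cap off any circle without vertices. So we may assume that every component contains a vortex vertex, and that every boundary circle of the surface $\Sigma$ contains a vertex.

Form $G_0^\circ$ as in Section~\ref{SS:cells}. Add auxiliary edges between its vertices until cutting along all edges leaves only disks. Glue these disks together along a spanning tree of their adjacency graph. The result is a single disk, so the edges that were not glued cut $\Sigma$ into a disk. Draw an arc beside each of these edges, and turn the arcs into chords. The chords also cut $\Sigma$ into a disk $\Delta$. Each cut raises the Euler characteristic by one, so the number of chords is $q=1-\chi(\Sigma)\le2c$. By Lemma~\ref{L:gate}, a canonical path crosses the chords at most $4q$ times in total.

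Cut the boundary circles into rims at the ends of the chords, and also between the last and the first vertex of each circle. Let $A$ be the union of the bags of the first and last boundary vertices of all rims. Then $|A|=O(1)$. As in $(\ast)$, all bags containing a given vortex vertex outside $A$ belong to one rim. For a rim $I$, let $G_I$ consist of the vertices in the bags of $I$, and of the vortex edges between them that have no end in $A$.

The universal cover of $\Sigma$ is tiled by copies of $\Delta$, glued along chords in the pattern of a tree of degree $2q$. Fix a central tile. The $O(1)$ tiles within $4q$ steps of it form a disk $\tilde\Delta$. Let $\tilde G$ consist of all lifts of vertices and edges of $G_0$ that are contained in $\tilde\Delta$, together with a fresh copy of $G_I$ for every lift of a rim $I$, glued along the boundary vertices on that rim. The lifted rims lie on the boundary of $\tilde\Delta$. Concatenating their path decompositions shows that $\tilde G$ is a $c$-vortex graph.

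The unfolding is the disjoint union of $\tilde G$ and the trees $T_a$ for $a\in A$. Every vertex and edge has $O(1)$ copies, and no distance is shortened. A canonical path through $a\in A$ lies in $T_a$. A canonical path avoiding $A$ lifts to $\tilde G$, starting in the central tile, because the lift changes tiles only when the path crosses a chord.
\end{proof}

\subsection{The construction}

Let $G$ be $K_t$-minor-free. In the decomposition of Theorem~\ref{Th:rs}, choose a part $B$ such that every component of $G-B$ has at most half of the vertices of $G$. The neighborhood $N(C)$ of each such component $C$ lies in an adhesion set of $B$. We build the unfolding in four steps.

\begin{enumerate}
\item Start with $G[B]$. For each component $C$ and distinct $a,a'\in N(C)$, add an edge $aa'$ whose weight is the length of a shortest $a$-to-$a'$ path with interior in $C$. Keep only the lightest among parallel edges. The resulting graph $G_B$ is a spanning subgraph of the torso, and it has the same distances between vertices of $B$ as $G$.

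\item Delete the apices from $G_B$. Apply Lemma~\ref{L:surface}, and then apply Lemma~\ref{L:vortex} to each resulting vortex graph. For each apex, add a separate shortest-path tree of $G_B$ rooted at that apex. This gives a planar unfolding $H_B$ of $G_B$.

\item For each component $C$, each $a\in N(C)$, and each copy of $a$ in $H_B$, attach at that copy a fresh shortest-path tree of $G[C\cup\{a\}]$ rooted at $a$.

\item Unfold each $G[C]$ recursively, and take the disjoint union with the graph built so far.
\end{enumerate}

The result is planar, since Step~3 adds only pendant trees. No step shortens a distance.

Consider a shortest path from $u$ to $v$. If it avoids $B$, then it lies in a single $G[C]$, and its length is realized in Step~4. Otherwise, let $a$ and $a'$ be its first and last vertices in $B$. Some copies of $a$ and $a'$ are at distance $d_G(a,a')$ in $H_B$. The trees attached to these copies realize the part of the path before $a$ and the part after $a'$. So~\eqref{E:unfold} holds.

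\subsection{Space analysis}

Each component $C$ adds at most $c^2$ edges to $G_B$. The weight of each is at most the total weight of the edges with an end in $C$. These edge sets are disjoint for different components, so $|G_B|=O(|G|)$ and $w(G_B)=O(w(G))$.

The unfolding $H_B$ has load $\lambda=\tilde O(1)$. Step~3 creates at most $c\lambda$ further copies of each vertex and edge. The recursion has depth $O(\log n)$, and the graphs at each depth are disjoint subgraphs of $G$. The total load is therefore $O(\lambda\log n)=\tilde O(1)$. Since minor-free graphs have $O(n)$ edges, $|H|=\tilde O(n)$.

If $G$ is unweighted, then $H$ has integer weights of total $\tilde O(n)$. Contract the edges of weight zero; by~\eqref{E:unfold} this never merges copies of different vertices. Then subdivide the other edges into unit edges. The result is an unweighted planar graph of size $\tilde O(n)$.

\subsection{Time analysis}

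The recursion makes $O(n)$ calls to Theorem~\ref{Th:rs}. In each vortex graph there are polynomially many gate points, canonical paths, and passages, and all of them can be listed explicitly. The hubs are found by the greedy procedure in Lemma~\ref{L:hit}. The remaining steps are shortest-path computations and direct manipulations of embedded graphs. The construction thus takes polynomial time, which completes the proof of Theorem~\ref{Th:main}.

\section{Distance Emulators and Other Consequences}

\begin{proof}[Proof of Corollary~\ref{C:emulator}]
The clique on the terminals gives the bound $k^2$. For the other bound we use~\cite[Theorem~1]{cgmw}: any $k'$ terminals in an $n'$-vertex undirected unweighted planar graph have a directed emulator of size $O(\sqrt{k'n'}\log^3n')$ with non-negative integer weights, computable in near-linear time.

Take the unweighted graph $H$ of Theorem~\ref{Th:main}, and make every copy of a terminal a terminal. Apply the planar theorem to each component of $H$. If the $i$th component has $n_i$ vertices and $k_i$ terminals, then
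\[
\sum_i\sqrt{k_in_i}~\le~\sqrt{\textstyle\sum_ik_i\cdot\sum_in_i}~=~\tilde O(\sqrt{k\cdot n}).
\]

In the union of these emulators, identify all copies of each terminal. By~\eqref{E:unfold}, no terminal distance is larger than in $G$. Conversely, a path between terminals splits into subpaths, each joining two copies within one of the emulators. Each subpath is at least as long as the distance in $G$ between the corresponding terminals. By the triangle inequality, no terminal distance is smaller than in $G$. Edges heavier than $n$ lie on no shortest path between terminals and can be deleted.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:labels}]
The label of $v$ lists, for each of its $\tilde O(1)$ copies, the component of $H$ containing the copy and its label in that component. For oracles, store the sets $f(v)$ and an oracle for $H$. In both cases a query evaluates~\eqref{E:unfold} with $\tilde O(1)$ planar queries.
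\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:char}]
Suppose $\mathcal C$ excludes a minor. Every weighted graph has a weighted minor with $O(k^4)$ vertices that preserves the distances among $k$ given terminals~\cite{knz}. So we may assume $n=O(k^4)$. Apply Theorem~\ref{Th:main}, and connect the components of $H$ by very heavy edges. List exactly $\lambda=\tilde O(1)$ copies of each terminal, with repetitions if necessary.

Number the terminals in binary. For $i,j\le\lambda$ and a bit position $p$, place each terminal at its $i$th copy if its $p$th bit is zero, and at its $j$th copy otherwise. This gives $\lambda^2\lceil\log_2k\rceil$ planar metrics. Every pair of copies of two distinct terminals occurs in one of them, so their minimum is $d_G$.

Now suppose that every graph is a minor of a member of $\mathcal C$. Take a model of the complete bipartite graph $K=K_{\lfloor k/2\rfloor,\lceil k/2\rceil}$. Give weight $0$ to the edges inside branch sets, weight $1$ to the edges representing edges of $K$, and weight $2$ to all other edges. This shows that $d_K$ is a $\mathcal C$-metric.

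Let $H$ be a planar graph containing $V(K)$ with $d_H\ge d_K$. Contract its edges of weight zero, and view the other edges as segments. The open balls of radius $1/2$ around the terminals are connected and pairwise disjoint. No point lies in three of the closed balls, because $K$ has no triangle. If $d_H(u,v)=1$, then the closed balls of $u$ and $v$ touch. Contracting the balls shows that these pairs form a minor of a subdivision of $H$, so there are at most $3k$ of them. As $K$ has $\Omega(k^2)$ edges, $\Omega(k)$ planar metrics are needed.
\end{proof}

\appendix
\section{Missing Details}
\label{A:details}

\begin{proof}[Proof of Lemma~\ref{L:light}]
Write $g_i=d_G(h,a_i)$. Take a balanced binary tree whose nodes are intervals $J$ of $\{1,\dots,m\}$ and whose leaves are the singletons. For each node $J$ define
\[
L_J=\sum_{i,\,i+1\in J}d_G(a_i,a_{i+1}),\qquad
g_J=\min_{i\in J}g_i,\qquad
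D_J=\max(0,\;g_J-L_J).
\]
Give the edge from $J$ to its child $J'$ the weight $D_{J'}-D_J$. This is non-negative, because $g_{J'}\ge g_J$ and $L_{J'}\le L_J$. Add a root representing $h$, and join it to the top node $J_0$ by an edge of weight $D_{J_0}\le g_1$. Each node $J$ is then at distance $D_J$ from the root. In particular the $i$th leaf is at distance $g_i$.

Let $J$ be the lowest common ancestor of leaves $i$ and $j$. Their distance in the tree is $g_i+g_j-2D_J$. This equals $g_i+g_j$ if $D_J=0$, and is at least $2L_J$ otherwise. In both cases it is at least $d_G(a_i,a_j)$.

Finally, for a child $J'$ of $J$ the triangle inequality gives $D_{J'}\le g_{J'}\le g_J+L_J\le D_J+2L_J$. So the two edges below $J$ weigh at most $4L_J$ together. The values $L_J$ on one level sum to at most $L$, and there are $\lceil\log_2m\rceil$ levels of internal nodes. All weights are integer combinations of distances in $G$.
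\end{proof}

\end{document}
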